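# Torsion vanishing for all Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the torsion vanishing conjecture of Hamann and Lee at hyperspecial level for every Shimura datum and all primes $p\ne\ell$. It follows from a theorem that holds at every level and for every local group. If a mod $\ell$ representation of $G(\mathbb Q_p)$ in the cohomology has a degenerate Whittaker model for a nilpotent element $f$, then its degree is at least the codimension of the Springer fibre of $f$ in the Hodge–Tate flag variety. The proof is a non-stationary phase argument on the generic fibre.

## 1. Results

Let $(\mathbf G,\mathbf X)$ be any Shimura datum, with Shimura varieties of dimension $d$. Let $p\neq\ell$ be primes, and put $\Lambda=\overline{\mathbb F}_\ell$ and $G=\mathbf G_{\mathbb Q_p}$. Fix a neat level $K^p$, a square root of $p$ in $\Lambda$, and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$.

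Suppose $G$ is unramified and $K_p$ is hyperspecial. A maximal ideal $\mathfrak m$ of $\Lambda[K_p\backslash G(\mathbb Q_p)/K_p]$ has an unramified parameter $\phi_{\mathfrak m}$. Call $\mathfrak m$ *generic* if
$$H^2\big(W_{\mathbb Q_p},(\hat{\mathfrak g}/\hat{\mathfrak t})_{\phi_{\mathfrak m}}\big)=0 .$$
This is the condition of [HL, Remark 1.7]. It is weaker than [HL, Definition 1.1].

**Theorem A.** *If $\mathfrak m$ is generic, then*
$$H^i(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}=0\ \ (i<d),\qquad H^i_c(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}=0\ \ (i>d).$$

This proves [HL, Conjecture 1.2] in full, together with the strengthening proposed in [HL, Remark 1.7].

**Previous results.** Unitary cases are due to Boyer [Bo], Caraiani–Scholze [CS1, CS2], Koshikawa [Ko] and Santos, and Hilbert modular cases to Caraiani–Tamiozzo [CT]. Hamann–Lee [HL, Theorem 1.10] treat PEL data of types A and C for a list of local groups. Further cases are in [DHKZ, Pe]. The best previous result known to me is that of Yang–Zhu [YZ]: Theorem A holds if the datum is of abelian type, $p>2$, and $\ell$ exceeds the Coxeter number of every simple factor of $\mathbf G^{\rm ad}$. Theorem A removes all three restrictions. In particular, it covers the Shimura varieties of types $E_6$ and $E_7$.

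Now let $G$ be arbitrary. Consider the admissible representations
$$\Pi^i=\varinjlim_{K_p}H^i(\mathrm{Sh}_{K^pK_p},\Lambda),\qquad \Pi^i_c=\varinjlim_{K_p}H^i_c(\mathrm{Sh}_{K^pK_p},\Lambda).$$
Let $\mathfrak g=\operatorname{Lie}G^{\rm der}$, with Killing form $\kappa$. Fix a character $\psi_0:\mathbb Q_p\to\Lambda^\times$ with kernel $\mathbb Z_p$.

A *Whittaker pair* $(\lambda,f)$ consists of a $\mathbb Q_p$-cocharacter $\lambda$ of $G^{\rm der}$, with grading $\mathfrak g=\bigoplus\mathfrak g_i$, and an element $f\in\mathfrak g_{-2}$. It defines the group $N_\lambda=\exp(\mathfrak g_{\ge2})$ and its character $\psi_f(\exp Y)=\psi_0(\kappa(f,Y))$. The twisted coinvariants $\Pi\mapsto\Pi_{N_\lambda,\psi_f}$ are exact on smooth representations, because $N_\lambda$ is a union of pro-$p$ groups.

Let $\mathrm{Fl}$ be the Hodge–Tate flag variety. It is the conjugacy class of parabolic subalgebras of $\mathfrak g_{\overline{\mathbb Q}_p}$ opposite to the one defined by the Hodge filtration, and it has dimension $d$. Put
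$$\mathrm{Fl}^f=\{\mathfrak p\in \mathrm{Fl}: f\in\mathfrak p\},\qquad \delta(f)=\dim \mathrm{Fl}^f .$$

**Theorem B.** *For every Whittaker pair $(\lambda,f)$,*
$$(\Pi^i)_{N_\lambda,\psi_f}=0\ \ (i<d-\delta(f)),\qquad (\Pi^i_c)_{N_\lambda,\psi_f}=0\ \ (i>d+\delta(f)).$$
*In particular, if $G$ is quasi-split, no subquotient of $\Pi^i$ for $i<d$, or of $\Pi^i_c$ for $i>d$, is Whittaker-generic.*

Here *Whittaker-generic* means generic for some Whittaker datum. The last assertion is the case where $\lambda$ is the sum of the positive coroots and $f$ is regular. Such an $f$ lies in a unique parabolic of each type, so $\delta(f)=0$.

Theorem B also bounds the non-generic part. For example, if $\mathrm{Fl}=\mathbb P^{n-1}$ and $f\in\mathfrak{sl}_n$ has $r$ Jordan blocks, then $\delta(f)=r-1$. For Siegel varieties of genus $g$ and $f$ a long root vector, $d-\delta(f)=g$.

**Corollary C.** *Suppose $G\simeq\prod_j\operatorname{Res}_{F_j/\mathbb Q_p}\mathrm{GL}_{n_j}$, for any finite extensions $F_j/\mathbb Q_p$. Let $\phi$ be a semisimple parameter over $\Lambda$ of weakly Langlands–Shahidi type, with arbitrary ramification. Then $(\Pi^i)_\phi=0$ for $i<d$ and $(\Pi^i_c)_\phi=0$ for $i>d$.*

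This is the mod $\ell$ case of [HL, Conjecture 6.6] for these groups. Earlier results for ramified parameters [HL, Ng, Zo] assume stronger genericity. I do not prove Conjecture 6.6 for other groups.

**Method.** Following Rodier [Ro] and Mœglin–Waldspurger [MW], we detect Whittaker models by characters of small congruence subgroups (§2). These characters give wildly ramified local systems on the Shimura variety. Their "phase" is controlled by the geometric Sen operator of Pan [Pa] and Rodríguez Camargo [RC] (§3), and it is stationary only over $\mathrm{Fl}^f$. The main new step is that the cohomology vanishes away from $\mathrm{Fl}^f$ (§5). Near $\mathrm{Fl}^f$ we apply Artin vanishing (§§4, 6). The idea of looking at Whittaker coefficients was suggested by the exactness theorems of Færgeman–Raskin [FR] in geometric Langlands.

## 2. Reduction to characters of congruence subgroups

We may assume $d>0$. Fix a Whittaker pair $(\lambda,f)$ and a graded lattice $\mathfrak l=\bigoplus\mathfrak l_i\subset\mathfrak g$ with $[\mathfrak l,\mathfrak l]\subset p^2\mathfrak l$ and $\kappa(f,\mathfrak l)\subset\mathbb Z_p$.

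For large $m$, the set $K_m=\exp(p^m\mathfrak l)$ is a compact open subgroup of $G^{\rm der}(\mathbb Q_p)$ that meets the centre trivially. It normalizes $K_{m'}$ for $m'\ge m$. By the Campbell–Hausdorff formula, $\log$ induces group isomorphisms
$$K_m/K_{m'}\simeq p^m\mathfrak l/p^{m'}\mathfrak l\qquad(m\le m'\le 2m).\tag{2.1}$$
For large $n$ we therefore have a homomorphism and a character
$$\varphi_n:K_{6n}\to\mathbb Z/p^{4n},\quad \varphi_n(k)=p^{-6n}\kappa(f,\log k),\qquad \psi_n=\psi_0(p^{-4n}\varphi_n).$$
Write $\Pi[\psi_n]$ for the $\psi_n$-eigenspace of $K_{6n}$. The symbol $K_Z$ will denote an open pro-$p$ subgroup of the centre of $G(\mathbb Q_p)$.

**Lemma 2.1.** *Let $\Pi$ be smooth with $\Pi_{N_\lambda,\psi_f}\ne0$. Then for some $K_Z$ we have $\Pi^{K_Z}[\psi_n]\neq0$ for all large $n$.*

*Proof.* Choose $v\in\Pi$ with nonzero image $\bar v$ in the coinvariants, and choose $K_Z$ fixing $v$. Conjugation by $\lambda(p)^{-5n}$ takes $(K_{6n},\psi_n)$ to $(\exp\mathfrak l',\psi')$, where
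$$\mathfrak l'=\bigoplus_i p^{6n-5ni}\mathfrak l_i,\qquad \psi'(\exp Y)=\psi_0(\kappa(f,Y)).$$
By Campbell–Hausdorff and successive approximation, every $k\in\exp\mathfrak l'$ is a product $uk^-$ with $u\in\exp\mathfrak l'_{\ge2}$ and $k^-\in\exp\mathfrak l'_{\le1}$. We have $\psi'(k^-)=1$. Since $\mathfrak l'_{\le1}\subset p^n\mathfrak l$, all such $k^-$ fix $v$ when $n$ is large.

Hence $\psi'(k)^{-1}kv$ has image $\bar v$ for every $k$. Its average over $k$ is a nonzero $\psi'$-eigenvector fixed by $K_Z$. ∎

**Theorem 2.2.** *Fix $K_Z$. For all large $n$ and all $i>d+\delta(f)$, we have $(\Pi^i_c)^{K_Z}[\psi_n]=0$.*

By Poincaré duality, $(\Pi^i)^{K_Z}[\psi_n]$ is dual to $(\Pi_c^{2d-i})^{K_Z}[\psi_n^{-1}]$. The character $\psi_n^{-1}$ belongs to $-f$, and $\delta(-f)=\delta(f)$. So Theorem 2.2 and Lemma 2.1 imply Theorem B.

Put $K=K_{m_0}$, where $m_0$ will be chosen in §6 independently of $n$. Let $X=\mathrm{Sh}_{K^pK_ZK}$. As $K$ meets the centre trivially, the varieties $\mathrm{Sh}_{K^pK_ZK_m}$ form a pro-étale $K$-torsor $\tilde X\to X$.

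The character $\psi_n$ defines a rank one local system on $\tilde X/K_{6n}$. Let $\mathbb L_n$ be its pushforward to $X$, normalized so that
$$(\Pi_c^i)^{K_Z}[\psi_n]=H^i_c(X_{\mathbb C_p},\mathbb L_n).\tag{2.2}$$

## 3. Input from $p$-adic Hodge theory

We regard $X$ as a variety over a finite extension $E/\mathbb Q_p$, which we enlarge freely. We use the same letters for analytifications. Cohomology is always geometric. The following known facts hold for all Shimura data.

**(H1)** There is a smooth projective toroidal compactification $j:X\to\bar X$ whose boundary $\partial$ has strict normal crossings. It maps to the normal minimal compactification by $h:\bar X\to X^*$, and $h^{-1}(X)=X$. A power of $\omega=\Omega^d_{\bar X}(\log\partial)$ is the pullback of an ample bundle on $X^*$. See [Pi] and [Mu, Proposition 3.4].

**(H2)** Let $\mathcal V$ be the canonical extension of the filtered automorphic bundle with connection attached to the adjoint representation $\mathfrak g$. Then $\operatorname{gr}\mathcal V=\operatorname{gr}^{-1}\oplus\operatorname{gr}^0\oplus\operatorname{gr}^1$ is a bundle of graded Lie algebras. There is a Kodaira–Spencer isomorphism $\mathrm{KS}:T_{\bar X}(-\log\partial)\simeq\operatorname{gr}^{-1}$, and the Higgs field $\operatorname{gr}\nabla$ equals $\operatorname{ad}\circ\,\mathrm{KS}$. See [Mu, Har, RC].

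**(H3)** The torsor $\tilde X$ extends to a pro-Kummer-étale $K$-torsor $\bar X_\infty\to\bar X$. For the local system $\mathbb V=\bar X_\infty\times^K\mathfrak g$ there is an isomorphism
$$\mathcal V\otimes\mathcal O\mathbb B_{\rm dR,log}\simeq\mathbb V\otimes\mathcal O\mathbb B_{\rm dR,log}$$
compatible with filtrations, connections and Lie brackets. See [DLLZ2, Theorems 3.2.12 and 5.3.1] and the account in [RC, §§2.2, 4].

We make (H3) explicit. A *chart* is an affinoid open $U\subset\bar X$ on which the $\operatorname{gr}^i$ are free, together with a map $T=(T_1,\dots,T_d)$ to the closed unit polydisc. We require that $T$ be a composite of rational embeddings and finite étale maps, and that $\partial\cap U=\{T_1\cdots T_d=0\}$. Finitely many charts cover $\bar X$. On a chart put
$$\xi_j=\mathrm{KS}(T_j\,\partial/\partial T_j),\qquad\theta_j=\operatorname{ad}\xi_j.$$
The $\xi_j$ form a basis of $\operatorname{gr}^{-1}$. The $\theta_j$ commute, satisfy $\theta_j^3=0$, and kill $\operatorname{gr}^{-1}$.

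Let $U_\infty\to U_{\mathbb C_p}$ be the tower obtained by extracting all roots of the $T_j$. Its group is $\Gamma=\hat{\mathbb Z}(1)^d$. Then $Y_U=\bar X_\infty\times_{\bar X}U_\infty$ is a log affinoid perfectoid $K\times\Gamma$-torsor over $U_{\mathbb C_p}$. Functions from finite levels are dense in its completed ring of functions $\mathcal O(Y_U)$ [DLLZ1, §§5.3–5.4].

**Lemma 3.1.** *There is a Lie algebra isomorphism $P:\operatorname{gr}\mathcal V\otimes\mathcal O(Y_U)\to\mathfrak g\otimes\mathcal O(Y_U)$ with*
$$k^*P=\operatorname{Ad}(k)^{-1}P\quad(k\in K),\qquad \gamma^*P=P\exp\Big(\sum_j c_j(\gamma)\theta_j\Big)\quad(\gamma\in\Gamma).\tag{3.1}$$
*Here $c:\Gamma\to\mathbb Z_p^d$ is the projection, for a suitable trivialization of $\mathbb Z_p(1)$. The restriction of $P$ to $\operatorname{gr}^{-1}$ is $\Gamma$-invariant and independent of the chart.*

*Proof.* Take $\operatorname{gr}^0$ in (H3) and trivialize Tate twists. Over $U_\infty$, the sheaf $\operatorname{gr}^0\mathcal O\mathbb B_{\rm dR,log}$ is a polynomial ring $\hat{\mathcal O}[z_1,\dots,z_d]$. Up to fixed signs, $\gamma$ translates $z_j$ by $c_j(\gamma)$, and the Higgs field is given by the $\partial/\partial z_j$ [DLLZ2, §§2.3–2.4].

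The comparison is thus a polynomial matrix $P(z)$. Compatibility with Higgs fields says that $P(z)=P(0)\exp(\pm\sum z_j\theta_j)$. Put $P=P(0)$. Equivariance of $P(z)$ gives (3.1). On $\operatorname{gr}^{-1}$ we have $P=P(z)$, which does not depend on the chart. ∎

The matrices $P$, $P^{-1}$ and $\theta_j$ are bounded, since $Y_U$ is affinoid. For a geometric point $y$ of $\bar X_\infty$ put
$$\mathfrak n_y=P(y)(\operatorname{gr}^{-1}).$$
This is the nilradical of a parabolic in $\mathrm{Fl}$, namely the Hodge–Tate period of $y$.

Since $\bigwedge^d\operatorname{gr}^{-1}=\omega^{-1}$, each linear form $s$ on $\bigwedge^d\mathfrak g_{\overline{\mathbb Q}_p}$ gives a section $s\circ\bigwedge^dP$ of $\omega\otimes\hat{\mathcal O}$ on $\bar X_\infty$. We denote this section by $s$ as well.

## 4. Affinoid subsets of the minimal compactification

For Hodge type data, the following property of the period map goes back to Scholze [S2]. In general we deduce it from Witaszek's theorem [Wi, Theorem 1.2]: *a line bundle on a proper $\mathcal O_E$-scheme is semiample if it is semiample on both the generic and the special fibre.*

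**Proposition 4.1.** *Let $s_0,\dots,s_r$ span the dual of $\bigwedge^d\mathfrak g_{\overline{\mathbb Q}_p}$. Assume $(k-1)s_j\in p\sum_i\overline{\mathbb Z}_ps_i$ for all $k\in K$ and all $j$. Then the locus $|s_j|=\max_i|s_i|$ is the preimage of a quasi-compact open $\bar X(s_j)\subset\bar X$. Moreover, $\bar X(s_j)$ is the preimage under $h$ of an affinoid open of $X^*$.*

*Proof.* **Step 1: approximation.** Work on a chart $U$ and trivialize $\omega$. The functions $s_j$ on $Y_U$ have no common zero, so $|s|:=\max_i|s_i|$ is bounded below. Choose functions $s_j'$ on a finite Galois subcover, with group $\mathcal G$, such that $|s_j'-s_j|\le|p|\,|s|$ everywhere.

The hypothesis on $K$ and the $\Gamma$-invariance of $s_j$ give $|\sigma^*s'_j-s_j|\le|p|\,|s|$ for all $\sigma\in\mathcal G$. The norm $\prod_\sigma\sigma^*s_j'$ is a function on $U_{\mathbb C_p}$, and it lies within $|p|\,|s|^{\#\mathcal G}$ of $s_j^{\#\mathcal G}$.

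Do this on a finite cover by charts $U_\alpha$. After taking powers, approximating, and enlarging $E$, we obtain an integer $N\ge 1$ and sections $t_{\alpha j}\in H^0(U_\alpha,\omega^N)$ over $E$ with
$$|t_{\alpha j}-s_j^N|\le|p|\,|s|^N.\tag{4.1}$$
The rational subset $U_{\alpha j}=\{|t_{\alpha j}|=\max_i|t_{\alpha i}|\}$ has preimage $\{|s_j|=|s|\}$ over $U_\alpha$. Put $\bar X(s_j)=\bigcup_\alpha U_{\alpha j}$.

**Step 2: a model.** By Raynaud's theory, blowing up and normalizing a projective model gives a normal flat projective model $\mathfrak X/\mathcal O_E$ of $\bar X$ in which each $U_{\alpha j}$ is the tube of an open subset of the special fibre $\mathfrak X_s$. By normality, functions bounded by $1$ on such tubes are integral.

By (4.1), the sections $t_{\alpha j}|_{U_{\alpha j}}$ all have absolute value $|s|^N$. They are therefore local generators of a line bundle on the formal completion of $\mathfrak X$. This bundle algebraizes to a line bundle $\mathcal L$ on $\mathfrak X$ extending $\omega^N$.

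Again by (4.1), $t_{\alpha j}-t_{\beta j}\in p\mathcal L$ on overlaps. So these sections glue to global sections $\bar t_0,\dots,\bar t_r$ that generate $\mathcal L|_{\mathfrak X_s}$. The set $\bar X(s_j)$ is the tube of $\{\bar t_j\ne0\}$.

**Step 3: contraction.** By (H1) and Witaszek's theorem, $\mathcal L$ is semiample. Let $g:\mathfrak X\to\mathfrak X^*$ be the associated contraction, so that $g_*\mathcal O=\mathcal O$ and $\mathcal L^m=g^*\mathcal A$ for some $m\geq1$ and some ample $\mathcal A$. The generic fibre of $g$ is $h$.

Let $\mathfrak X_s\to Z\xrightarrow{\nu}\mathfrak X^*_s$ be the Stein factorization. The map $\nu$ is a finite homeomorphism, because $g$ has geometrically connected fibres. By the projection formula, $\bar t_j^{\,m}$ descends to a section of the ample bundle $\nu^*\mathcal A$. Its non-vanishing locus $Z_j$ is affine.

The open set $\nu(Z_j)$ is then affine by Chevalley's theorem. Its tube in $X^*$ is an affinoid whose preimage is $\bar X(s_j)$. ∎

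## 5. Non-stationary phase

In this section $C$ is any complete algebraically closed extension of $\mathbb C_p$, and $\|\cdot\|$ is the supremum norm. Fix compatible $p$-power roots of unity.

Let $\mathbb B$ be the closed unit polydisc over $C$. Every $\mathbb Z/p^a$-torsor on $\mathbb B$ is a Kummer torsor $z^{p^a}=u$, where $u$ is a unit with $u(0)=1$. Such a unit satisfies $\|u-1\|<1$.

**Lemma 5.1.**

1. *If $u\equiv1\bmod p^{b+2}$ with $0\le b\le a$, the monodromy group lies in $p^b\mathbb Z/p^a$. In particular, every $\mathbb Z/p^a$-torsor on $\mathbb B$ splits on $p^{a+2}\mathbb B$.*
2. *Suppose that all coefficients of $u$ of degree $\ge2$ are divisible by $p^a$, and that some linear coefficient is not. Then $R\Gamma(\mathbb B,L)=0$ for the rank one local system $L$ given by any faithful character $\mathbb Z/p^a\to\Lambda^\times$.*

*Proof.* (1) The series $\exp(p^{-b}\log u)$ converges to a $p^b$-th root of $u$.

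(2) Let $\beta$ be a linear coefficient of maximal absolute value. The function $w=(u-1)/\beta$ reduces to a nonzero linear form, so it is part of a coordinate system on $\mathbb B$. Discs are $\Lambda$-acyclic, so we may assume that $\mathbb B$ is a disc and $u=1+\beta w$.

The total space of the torsor is the preimage of a closed disc under $z\mapsto z^{p^a}$, so it is a disjoint union of closed discs. Its cohomology is the permutation representation on the components, placed in degree $0$. A faithful character occurs there only if the torsor splits.

If the torsor split, $u$ would have a $p^a$-th root $1+p^{-a}\beta w+\cdots$ of norm $1$. This is impossible since $|\beta|>|p|^a$. ∎

The next lemma says that small monodromy forces a small Sen operator. Let $D=\{|S-1|\le|p|^2\}$ be a disc over $C$. Let $D_\infty\to D$ be the $\mathbb Z_p(1)$-torsor of $p$-power roots of $S$, and let $\gamma$ generate $\mathbb Z_p(1)$.

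**Lemma 5.2.** *Let $H\subset \mathrm{GL}_r(\mathbb Z_p)$ be a closed subgroup, $\tilde D\to D$ a pro-étale $H$-torsor, and $Y=\tilde D\times_DD_\infty$. Let $F$ be a linear form on $M_r(\mathbb Q_p)$, and let $\varepsilon<1$. Suppose that $P\in \mathrm{GL}_r(\mathcal O(Y))$ and $Q\in \mathrm{GL}_r(\mathcal O(D))$ satisfy, for all $k\in H$,*
$$k^*P=k^{-1}P,\qquad\gamma^*P=PQ,\qquad\|P^{\pm1}\|\le M,$$
$$\|k-1\|\le\varepsilon,\qquad\|Q-1\|\le\varepsilon,\qquad|F(k-1)|\le\eta .$$
*Then $\|F(P(Q-1)P^{-1})\|=O(\eta+\varepsilon^2)$. The implied constant depends only on $p$, $F$ and $M$.*

*Proof.* We use two standard facts.

(i) *If $g\in\mathcal O(Y)$ and $\|k^*g-g\|\le\rho$ for all $k\in H$, then $g\in\mathcal O(D_\infty)+O(\rho)$.* Indeed, $D_\infty$ is affinoid perfectoid. By almost purity, $H^1_{\rm cont}(H,\mathcal O^+(Y))$ is killed by $p$, and $\mathcal O(Y)^H=\mathcal O(D_\infty)$ [S1, Lemma 4.10]. Apply this to a rescaling of the cocycle $k^*g-g$.

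(ii) *There is a bounded $\gamma$-invariant projection $\tau:\mathcal O(D_\infty)\to\mathcal O(D)$ with $\|g-\tau g\|=O(\|\gamma^*g-g\|)$.* This is Tate's normalized trace. As $D$ is a rational subset of the torus, there is a decomposition of Banach spaces
$$\mathcal O(D_\infty)=\widehat{\bigoplus}_{i\in\mathbb Z[1/p]\cap[0,1)}\mathcal O(D)S^i.$$
On each summand with $i\neq0$, the operator $\gamma-1$ is a scalar of absolute value at least $|p|$. The constants obtained over $\mathbb C_p$ work over $C$ by base change.

By (i) and (ii), a function that $H$ and $\gamma$ move by $O(\varepsilon)$ lies in $\mathcal O(D)+O(\varepsilon)$. So there are $A,A'\in M_r(\mathcal O(D))$ with
$$A=P^{-1}+O(\varepsilon),\qquad A'=P+O(\varepsilon).$$
Put $\rho=\eta+\varepsilon^2$ and $g=F(PA)$. Since $PA=1+O(\varepsilon)$, we have
$$k^*g-g=F\big((k^{-1}-1)PA\big)=O(\rho).$$
By (i), $g=g'+O(\rho)$ for some $g'\in\mathcal O(D_\infty)$.

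Put $b=F(A'(Q-1)A)$, which lies in $\mathcal O(D)$. Then
$$\gamma^*g'-g'=F(P(Q-1)A)+O(\rho)=b+O(\rho).$$
The projection $\tau$ kills the left side and fixes $b$, so $b=O(\rho)$. Finally, $b=F(P(Q-1)P^{-1})+O(\varepsilon^2)$. ∎

Give $\mathfrak g$ the norm defined by $\mathfrak l$, and put $\mathcal F_n=j_!\mathbb L_n$.

**Proposition 5.3.** *Let $V'\subset\bar X_{\mathbb C_p}$ be a quasi-compact open. Suppose there is $c>0$ with $\|\kappa(f,\cdot)|_{\mathfrak n_y}\|\ge c$ for all rank one geometric points $y$ above $V'$. Then $R\Gamma(V',\mathcal F_n)=0$ for all large $n$.*

*Proof.* By the Čech spectral sequence of a finite cover, it suffices to treat an affinoid $U\subset V'$ contained in a chart.

**Step 1: reduction to small polydiscs.** Let $B_m=\{b\in\mathbb G_m^d:|b_j-1|\le|p|^m\}$. Pull back the étale map $T$ on $U$ along $(b,x)\mapsto b\cdot T(x)$. The result is a quasi-compact separated étale space over $B_2\times U$, with a section over $\{1\}\times U$.

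This section extends to $B_{m_1}\times U$ for some $m_1$, by the limit property of étale sites [S3, Proposition 11.23]. We obtain a morphism
$$a:B_{m_1}\times U\to U,\qquad a(1,x)=x,\qquad T(a(b,x))=b\cdot T(x).$$
For $9n\ge m_1$, the section $b=1$ makes $R\Gamma(U,\mathcal F_n)$ a retract of $R\Gamma(B_{9n}\times U,a^*\mathcal F_n)$.

Push forward to $U$ and compute stalks by [Hu, Proposition 2.6.1]. It suffices to prove
$$R\Gamma(B_{9n}\times x,\ a_x^*\mathcal F_n)=0\tag{5.1}$$
for every geometric point $x:\operatorname{Spa}(C,C^+)\to U$, for all $n$ larger than a bound independent of $x$.

If $x$ lies in $\partial$, then so does the image of $a_x$, and the sheaf is zero. Otherwise $a_x$ lands in $X$, and the sheaf is a local system. Its cohomology is that of the spectrum of the affinoid algebra [Hu, §3.2], so we may take $C^+=\mathcal O_C$.

**Step 2: the monodromy is small.** Let $y\in\tilde X(C)$ lie above $x$. Let $H_s\subset K$ be the monodromy group of $a_x^*\tilde X$ on $B_s$, based at $y$. By (2.1) and Lemma 5.1(1),
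$$H_s\subset K_m\ \Longrightarrow\ H_{s+m'-m+2}\subset K_{m'}\qquad(m\le m'\le2m).$$
Start from $H_{m_1}\subset K_{m_0}$. After $O(\log n)$ steps we get $H_s\subset K_{6n}$ with $s=6n+O(\log n)$. Thus $H_{7n}\subset K_{6n}$ for large $n$, uniformly in $x$ and $y$.

It follows that $\tilde X/K_{6n}\to X$ splits over $B_{7n}$. There $a_x^*\mathcal F_n$ is a direct sum of rank one local systems $L_y$, for various $y$ above $x$. Each $L_y$ is obtained from $\varphi_n:H_{7n}\to\mathbb Z/p^{4n}$ through a faithful character of $\mathbb Z/p^{4n}$.

**Step 3: a dichotomy.** Let $u$ be the Kummer unit on $B_{7n}$ of this $\mathbb Z/p^{4n}$-torsor, normalized to be $1$ at the centre. Expand $u$ in the coordinates $w_j=(b_j-1)/p^{9n}$ of $B_{9n}$. Since $u$ is an integral power series in the $p^{2n}w_j$, its coefficients of degree $\ge2$ are divisible by $p^{4n}$.

If some linear coefficient is not divisible by $p^{4n}$, then $R\Gamma(B_{9n},L_y)=0$ by Lemma 5.1(2). It remains to exclude the case where $u\equiv1\bmod p^{4n}$ on $B_{9n}$.

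**Step 4: excluding the second case.** In that case, Lemma 5.1(1) gives $\kappa(f,\log k)\in p^{10n-2}\mathbb Z_p$ for all $k\in H_{9n}$. Define $F(A)=\operatorname{tr}(\operatorname{ad}(f)A)$ on $\operatorname{End}(\mathfrak g)$, so that $F(\operatorname{ad}Y)=\kappa(f,Y)$. Since $H_{9n}\subset K_{6n}$, we obtain
$$\|\operatorname{Ad}k-1\|\le|p|^{6n},\qquad F(\operatorname{Ad}k-1)=O(|p|^{10n})\qquad(k\in H_{9n}).$$

Fix $j$. Map $D$ to $B_{9n}$ by $b_j=S^{p^{9n-2}}$ and $b_i=1$ for $i\neq j$. Let $\tilde D$ be the pullback to $D$ of the $H_{9n}$-subtorsor through $y$.

Choose compatible roots of all the $T_i(x)$. The $p$-power roots of $S$ have canonical prime-to-$p$ roots, given by the binomial series. These choices lift $D\to U$ to $D_\infty\to U_\infty$, and so give a map $Y\to Y_U$.

By (3.1), for a suitable generator $\gamma$, the pullback of $P$ satisfies the hypotheses of Lemma 5.2 with
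$$Q=\exp(p^{9n-2}\theta_j),\qquad\varepsilon=|p|^{6n},\qquad\eta=O(|p|^{10n}).$$
The bound $M$ depends only on the chart. We have $Q-1=p^{9n-2}\theta_j+O(|p|^{18n})$ and $P\theta_jP^{-1}=\operatorname{ad}(P\xi_j)$. Evaluating the conclusion of Lemma 5.2 at a point above $y$ gives
$$\kappa\big(f,P(y)\xi_j\big)=O(|p|^{n}),$$
with a constant independent of $n$, $x$ and $y$.

This holds for every $j$. The vectors $P(y)\xi_j$ form a basis of $\mathfrak n_y$, and $P^{-1}$ is bounded. Hence $\|\kappa(f,\cdot)|_{\mathfrak n_y}\|=O(|p|^n)$. For large $n$ this contradicts the hypothesis, which proves (5.1). ∎

## 6. Proof of Theorem 2.2

Embed $\mathrm{Fl}$ in the projective space of lines in $\bigwedge^d\mathfrak g$ by $\mathfrak p\mapsto\bigwedge^d\mathfrak n$, where $\mathfrak n$ is the nilradical of $\mathfrak p$. Let $x_1,\dots,x_r$ be the coordinates. Since $\mathfrak p=\mathfrak n^\perp$, the subvariety $\mathrm{Fl}^f$ is exactly the locus where $\kappa(f,\mathfrak n)=0$.

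Put $\delta=\delta(f)$. Choose linear forms $l_0,\dots,l_\delta$ over $\overline{\mathbb Q}_p$ with no common zero on $\mathrm{Fl}^f$. The function
$$\varrho=\max_i|l_i|\big/\max_j|x_j|$$
is continuous on the compact Berkovich space of $\mathrm{Fl}$. Choose an integer $e$ with $\varrho>|p|^e$ on $\mathrm{Fl}^f$. On the compact set $\{\varrho\le|p|^e\}$, the continuous function $\|\kappa(f,\cdot)|_{\mathfrak n}\|$ is nowhere zero, so it has a positive lower bound.

Now choose $m_0$ so large that Proposition 4.1 applies to each of the $\delta+1$ families $(l_i,p^ex_1,\dots,p^ex_r)$. Using the $i$-th family, define
$$V_i=\bar X(l_i),\qquad V_i'=\bigcup_j\bar X(p^ex_j).$$
Put $V=\bigcup_iV_i$ and $V'=\bigcap_iV_i'$. These quasi-compact opens cover $\bar X$, and $\varrho\le|p|^e$ above $V'$.

By Proposition 5.3, $\mathcal F_n$ has no cohomology on $V'$ or on $V\cap V'$ when $n$ is large. The comparison theorem [Hu, Theorem 3.7.2] and the Mayer–Vietoris sequence give
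$$H^i_c(X_{\mathbb C_p},\mathbb L_n)=H^i(\bar X,\mathcal F_n)=H^i(V,\mathcal F_n).$$

Since $X^*$ is separated, every intersection of some of the $V_i$ is the preimage of an affinoid $V^*\subset X^*$. By proper base change, $Rh_*\mathcal F_n$ is the extension by zero of $\mathbb L_n$ to $X^*$. This is a Zariski-constructible sheaf defined over a finite subfield of $\Lambda$.

Artin vanishing for affinoids [Han; BM, §7] says that such a sheaf has no cohomology on $V^*$ in degrees above $\dim V^*\le d$. The Čech spectral sequence for the $\delta+1$ opens $V_i$ gives $H^i(V,\mathcal F_n)=0$ for $i>d+\delta$. By (2.2), this proves Theorem 2.2, and hence Theorem B. ∎

## 7. Proof of Theorem A

The passage from Whittaker models to Hecke eigenvalues needs care, because $\ell$ may divide the pro-order of $K_p$. We use the basic theory of mod $\ell$ representations from [V1].

### 7.1. The Iwahori–Hecke algebra

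Choose a maximal split torus $A$ whose apartment contains the vertex of $K_p$. Let $T$ be its centralizer and $B=TN$ a Borel subgroup. Let $I\subset K_p$ be the corresponding Iwahori subgroup and $I^+$ its pro-$p$ radical. Put $T^0=T(\mathbb Q_p)\cap K_p$, so that $T(\mathbb Q_p)/T^0=X_*(A)$.

Let $R=\Lambda[X_*(A)]$, let $W$ be the relative Weyl group, and let $\Sigma$ be the set of indivisible relative roots. The rank one group of $a\in\Sigma$ is isogenous to the restriction of scalars of $\mathrm{SL}_2$ or $\mathrm{SU}_3$ from an unramified field, with residue cardinality $q$ say. In these two cases put, respectively,
$$n_a=1-q^{-1}e^{a^\vee},\qquad n_a=(1-q^{-2}e^{a^\vee/2})(1+q^{-1}e^{a^\vee/2}).$$
These are the numerators of the Gindikin–Karpelevich factors. Let $\Delta=\prod_{a\in\Sigma}n_a\in R^W$.

Identify $R^W$ with the spherical Hecke algebra by the Satake isomorphism. Grouping the root spaces of $\hat{\mathfrak g}$ into Frobenius orbits gives the usual formula
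$$\Delta(\mathfrak m)=\det\big(1-p^{-1}\phi_{\mathfrak m}(\mathrm{Frob})\mid\hat{\mathfrak g}/\hat{\mathfrak t}\big).$$
By local Tate duality, $\mathfrak m$ is generic if and only if $\Delta\notin\mathfrak m$.

The element $\Delta$ is invariant under $e^\nu\mapsto e^{-\nu}$, so it is self-adjoint for Poincaré duality. Theorem A therefore follows from:

$(*)$ *For $i<d$, the operator $\Delta$ is nilpotent on $H^i(\mathrm{Sh}_{K^pK_p},\Lambda)$.*

Let $\mathcal H=\Lambda[I\backslash G(\mathbb Q_p)/I]$. We recall Bernstein's presentation [Lu, §3]. We have $\mathcal H=\bigoplus_{w\in W}RT_w$, where $e^\nu=\delta_B^{1/2}(\nu(p))[I\nu(p)I]$ for dominant $\nu$. The subalgebra $R^W$ is central. For a simple reflection $s=s_a$ with parameter $q_a=[IsI:I]$,
$$T_sx=s(x)T_s+(x-s(x))(c_a-1),\qquad c_a=\frac{q_a\,n_{-a}}{1-e^{-a^\vee}},\qquad c_a+s(c_a)=1+q_a.$$
Extend $c_a$ to all roots by $W$-equivariance. Put $\mathbf 1_{K_p}=\sum_wT_w$. The map $z\mapsto z\mathbf 1_{K_p}$ on $R^W$ is the inverse Satake isomorphism.

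Identify $R$ with the left ideal $\mathcal H\mathbf 1_{K_p}$ by $x\mapsto x\mathbf 1_{K_p}$. On this module the relation above gives
$$(q_a-T_s)\cdot x=q_an_a\,\partial_a(x),\qquad \partial_a(x)=\frac{x-s(x)}{1-e^{a^\vee}}.\tag{7.1}$$
We also have Macdonald's formula
$$\mathbf 1_{K_p}\cdot x=\sum_{w\in W}w\Big(x\prod_{a>0}c_a\Big).\tag{7.2}$$
To see this, note that the left side is a $\operatorname{Frac}(R)$-linear combination of the $w(x)$, and that it is $W$-invariant by (7.1). So it equals $\sum_ww(xc)$ for some $c$. Since $T_s$ acts as $(c_a-1)+s\circ c_a$, the coefficient of the longest element $w_0$ gives $c=\prod_{a>0}c_a$.

### 7.2. Principal series

The following lemma is a variant of Kato's irreducibility criterion [Ka] that holds for all $\ell\ne p$.

**Lemma 7.1.** *Let $\chi$ be an unramified character of $T(\mathbb Q_p)$ with $\chi(\Delta)\neq0$. Then every nonzero subrepresentation of the normalized induction $i_B^G\chi$ is Whittaker-generic.*

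*Proof.* The representation $i_B^G\chi$ is itself Whittaker-generic, because the functions supported on the open cell form a copy of $C_c^\infty(N(\mathbb Q_p))$.

*Suppose first that $G$ is adjoint.* We show that $i_B^G\chi$ is irreducible.

In this case $X_*(A)$ is the weight lattice of the root system $\Sigma^\vee$. Let $\mathcal D:R\to R^W$ be the Weyl character operator. It is the composite of the Demazure operators $1-\partial_a$ along a reduced word for $w_0$.

By the Pittie–Steinberg theorem, $R$ is free of rank $|W|$ over $R^W$, and the pairing $(x,y)\mapsto\mathcal D(xy)$ is perfect ([St]; see also [KL, §1]). Both facts hold over $\mathbb Z$. So the operators $x\mathcal Dy$ span $\operatorname{End}_{R^W}(R)$.

By (7.1), the image of $\mathcal H[1/\Delta]$ in $\operatorname{End}_{R^W}(R)[1/\Delta]$ contains all the $\partial_a$. It is therefore the whole algebra. Source and target are free of rank $|W|^2$ over $R^W[1/\Delta]$, so $\mathcal H[1/\Delta]$ is a matrix algebra of size $|W|$.

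The module $(i_B^G\chi)^I=(i_B^G\chi)^{I^+}$ has dimension $|W|$, and $\Delta$ acts on it by $\chi(\Delta)\ne0$. Hence it is a simple $\mathcal H$-module.

Let $\sigma\subset i_B^G\chi$ be a nonzero subrepresentation. Its Jacquet module has an unramified quotient, so $\sigma^{I^+}\ne0$ by Jacquet's lemma. Thus $\sigma$ contains all of $(i_B^G\chi)^{I^+}$. The contragredient of $(i_B^G\chi)/\sigma$ is then a subrepresentation of $i_B^G\chi^{-1}$ without $I^+$-invariants. It is zero by the same use of Jacquet's lemma. This proves irreducibility.

*Now let $G$ be general.* Pull $\chi$ back to the torus of the simply connected cover $G^{\rm sc}$. Extend the result to an unramified character $\chi'$ of the torus of $G^{\rm ad}$, which is possible because $\Lambda^\times$ is divisible. The element $\Delta$ involves only cocharacters of $G^{\rm sc}$, so $\chi'(\Delta)\neq0$.

The principal series of $\chi$ and $\chi'$ have the same restriction to $G^{\rm sc}(\mathbb Q_p)$. The image of this group in $G^{\rm ad}(\mathbb Q_p)$ is normal of finite index. By Clifford theory the restriction is semisimple, and its constituents are conjugate under $G^{\rm ad}(\mathbb Q_p)$. One of them is Whittaker-generic, so all are. Since Whittaker-genericity depends only on the restriction to $G^{\rm sc}(\mathbb Q_p)$, the lemma follows. ∎

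### 7.3. Iwahori level

**Proposition 7.2.** *For $i<d$, the operator $\Delta$ is nilpotent on $H^i(\mathrm{Sh}_{K^pI},\Lambda)$.*

*Proof.* Suppose not. Then some character $\chi$ of $R$ with $\chi(\Delta)\ne0$ occurs in this finite-dimensional space.

The cover $\mathrm{Sh}_{K^pI^+}\to \mathrm{Sh}_{K^pI}$ is Galois, and its group $\mathcal T$ is a finite abelian quotient of $T^0$. For dominant $\nu$, the operators $U_\nu=[I^+\nu(p)I^+]$ commute with each other and with $T^0$. Since $I=T^0I^+$, the correspondence defining $U_\nu$ is the pullback, along either leg, of the one defining $[I\nu(p)I]$. So the Hochschild–Serre spectral sequence
$$H^a\big(\mathcal T,(\Pi^b)^{I^+}\big)\Rightarrow H^{a+b}(\mathrm{Sh}_{K^pI},\Lambda)$$
is equivariant for these operators.

It follows that for some $b\le i$, the generalized eigenspace $\mathcal E\subset(\Pi^b)^{I^+}$ for the eigenvalues $U_\nu\mapsto(\delta_B^{-1/2}\chi)(\nu(p))$ has $H^*(\mathcal T,\mathcal E)\neq0$. Then the prime-to-$\ell$ part of $\mathcal T$ has nonzero invariants in $\mathcal E$. The $\ell$-part of $\mathcal T$ fixes a nonzero vector among these invariants. Hence there is a nonzero eigenvector $v\in(\Pi^b)^I$ with these eigenvalues.

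Put $N_0=N(\mathbb Q_p)\cap I$ and $t=\nu(p)$. Then $U_\nu v$ is $\delta_B(t)^{-1}t$ applied to the average of $v$ over $t^{-1}N_0t$. These averages are nonzero, and the groups $t^{-1}N_0t$ exhaust $N(\mathbb Q_p)$. So $v$ has nonzero image in the Jacquet module $(\Pi^b)_N$, and $T(\mathbb Q_p)$ acts on that image by $\delta_B^{1/2}\chi$.

The Jacquet module is admissible and $T(\mathbb Q_p)$ is commutative, so this character is also a quotient of it. Frobenius reciprocity gives a nonzero map $\Pi^b\to i_B^G\chi$. Its image is Whittaker-generic by Lemma 7.1. Since $b<d$, this contradicts Theorem B. ∎

### 7.4. Hyperspecial level

Put $x_0=\prod_{a>0}n_a$. By (7.2) and the Weyl denominator formula,
$$\mathbf 1_{K_p}\,x_0\,\mathbf 1_{K_p}=q_{w_0}\,\Delta\,\mathbf 1_{K_p}\quad\text{in }\mathcal H,$$
where $q_{w_0}=[Iw_0I:I]$ is a power of $p$.

Let $\mathrm{res}$ and $\mathrm{cor}$ be pullback and trace for $\mathrm{Sh}_{K^pI}\to\mathrm{Sh}_{K^pK_p}$. The identity says that
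$$\mathrm{cor}\circ x_0\circ\mathrm{res}=q_{w_0}\Delta\quad\text{on }H^i(\mathrm{Sh}_{K^pK_p},\Lambda).$$
The map $\mathrm{res}$ commutes with $\Delta$. So if $\Delta^m=0$ at Iwahori level, then $\Delta^{m+1}=0$ at level $K_p$. Proposition 7.2 now gives $(*)$, and Theorem A follows. ∎

## 8. Proof of Corollary C

Every irreducible subquotient of $(\Pi^i)_\phi$ or $(\Pi^i_c)_\phi$ has Fargues–Scholze parameter $\phi$ [HL, §4.1]. By Theorem B, it suffices to show that an irreducible representation $\pi$ with this parameter is Whittaker-generic.

The Fargues–Scholze correspondence is compatible with products, Weil restriction, parabolic induction and reduction mod $\ell$. For $\mathrm{GL}_n$ in characteristic zero it is the usual semisimplified correspondence [FS, Theorems I.9.6 and IX.5.2]. So we may treat a single group $\mathrm{GL}_n(F)$, where the correspondence agrees with that of Vignéras [V2].

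Let $\rho_1,\dots,\rho_r$ be the supercuspidal support of $\pi$. Then $\phi=\bigoplus\phi_i$, where $\phi_i$ is the irreducible parameter of $\rho_i$. The weakly Langlands–Shahidi condition [HL, Definition 6.2] says that $H^2(W_F,\operatorname{Hom}(\phi_i,\phi_j))=0$ for $i\ne j$. By Tate duality, $\rho_i\not\simeq\rho_j\otimes|\det|$ for $i\ne j$.

A product of pairwise unlinked supercuspidal representations is irreducible [MS, §7]. Hence $\pi=\rho_1\times\cdots\times\rho_r$. Cuspidal representations of general linear groups are Whittaker-generic, and parabolic induction preserves this property [V1, III.1]. So $\pi$ is Whittaker-generic. ∎

## References

- [BM] B. Bhatt, A. Mathew, *The arc-topology*, Duke Math. J. 170 (2021).
- [Bo] P. Boyer, *Sur la torsion dans la cohomologie des variétés de Shimura de Kottwitz–Harris–Taylor*, J. Inst. Math. Jussieu 18 (2019).
- [CS1] A. Caraiani, P. Scholze, *On the generic part of the cohomology of compact unitary Shimura varieties*, Ann. of Math. 186 (2017).
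- [CS2] A. Caraiani, P. Scholze, *On the generic part of the cohomology of non-compact unitary Shimura varieties*, Ann. of Math. 199 (2024).
- [CT] A. Caraiani, M. Tamiozzo, *On the étale cohomology of Hilbert modular varieties with torsion coefficients*, Compos. Math. 159 (2023).
- [DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties*, arXiv:2408.01348.
- [DLLZ1] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic adic spaces: some foundational results*, Simons Symposia, Springer, 2023.
- [DLLZ2] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).
- [FR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.
- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
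- [Han] D. Hansen, *Vanishing and comparison theorems in rigid analytic geometry*, Compos. Math. 156 (2020).
- [Har] M. Harris, *Functorial properties of toroidal compactifications of locally symmetric varieties*, Proc. London Math. Soc. 59 (1989).
- [HL] L. Hamann, S. Y. Lee, *Torsion vanishing for some Shimura varieties*, with an appendix by D. Hansen, arXiv:2309.08705.
- [Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.
- [Ka] S. Kato, *Irreducibility of principal series representations for Hecke algebras of affine type*, J. Fac. Sci. Univ. Tokyo 28 (1981).
- [KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).
- [Ko] T. Koshikawa, *On the generic part of the cohomology of local and global Shimura varieties*, arXiv:2106.10602.
- [Lu] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).
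- [MS] A. Mínguez, V. Sécherre, *Représentations lisses modulo $\ell$ de $\mathrm{GL}_m(D)$*, Duke Math. J. 163 (2014).
- [Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).
- [MW] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).
- [Ng] K. H. Nguyen, *Categorical local Langlands and torsion classes of some Shimura varieties*, arXiv:2505.10724.
- [Pa] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).
- [Pe] H. Peng, *Fargues–Scholze correspondence and endoscopic classification for special orthogonal and unitary groups*, arXiv:2503.04623.
- [Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).
- [RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.
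- [Ro] F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. 466 (1975).
- [S1] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).
- [S2] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).
- [S3] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.
- [St] R. Steinberg, *On a theorem of Pittie*, Topology 14 (1975).
- [V1] M.-F. Vignéras, *Représentations $l$-modulaires d'un groupe réductif $p$-adique avec $l\ne p$*, Birkhäuser, 1996.
- [V2] M.-F. Vignéras, *Correspondance de Langlands semi-simple pour $\mathrm{GL}(n,F)$ modulo $\ell\neq p$*, Invent. Math. 144 (2001).
- [Wi] J. Witaszek, *Relative semiampleness in mixed characteristic*, arXiv:2106.06088.
- [YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, arXiv:2505.04329.
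- [Zo] K. Zou, *Categorical local Langlands for $\mathrm{GL}_n$ for parameters of Langlands–Shahidi type with integral coefficients*, arXiv:2504.06499.
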